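\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\PR}{\mathrm{PR}}
\newcommand{\CHSH}{\mathrm{CHSH}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title{On the Converse to the Duality of Additivity and Tensorization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Beigi and Gohari showed that the set of parameters at which an additive function of a source
is non-positive has the tensorization property. We prove the converse, for any number of
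parties. Every closed region that tensorizes and satisfies data processing is the zero set of
a finite additive function that is monotone under local operations. This function has a
single-letter formula and is the optimal rate in a source simulation problem. As a consequence,
every lower semicontinuous tensorizing scalar measure, maximal correlation included, is the
initial efficiency of a bounded additive rate region. Two counterexamples mark the limits of
the converse: the function cannot always be chosen convex in the parameter, and for two-way
channels it need not exist. For two-way channels we construct directly a measure that
tensorizes even when shared randomness is free. It shows that isotropic boxes $\PR_\eta$ cannot
be distilled for any $\eta\geq 1/2$. This proves a conjecture stated by Lang, V\'ertesi and
Navascu\'es, which Beigi and Gohari had established for $\eta\geq 1/\sqrt2$.
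\end{abstract}

\section{Introduction}
Information theory uses two kinds of correlation measures. Additive ones, such as mutual
information, grow linearly under independent repetition and bound the rate at which a task can
be performed. Tensorizing ones do not grow at all, and can show that a task is impossible at any
rate. Non-interactive distribution simulation~\cite{KA} illustrates the difference. Two parties
hold as many samples of a source $p$ as they wish and must produce one sample of $q$ without
communicating. The maximal correlation $\rho$ satisfies $\rho(p^n)=\rho(p)$ and cannot be
increased locally~\cite{Wits}, so $\rho(q)>\rho(p)$ rules the task out.

It may seem that additive measures have nothing to say here, since they diverge on $p^n$. The
exception is an additive measure that \emph{vanishes} on $p$, for then it must vanish on $q$ as
well. We show that this exception accounts for every obstruction to simulating one source from
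another.

\subsection{Additivity and tensorization}
The main theorem of Beigi and Gohari~\cite[Theorem~1]{BG} starts from an additive rate region
and maximizes over it a function that is affine in a parameter $\lambda$. The resulting function
$G_\lambda$ satisfies $G_\lambda(p^n)=nG_\lambda(p)$, and hence the region
\begin{align}\label{eq:dual}
\Upsilon(p)=\{\lambda \,|\, G_\lambda(p)\leq 0\}
\end{align}
satisfies $\Upsilon(p^n)=\Upsilon(p)$. They note that additivity over products of different
sources gives $\Upsilon(p\times q)=\Upsilon(p)\cap\Upsilon(q)$, and they obtain data processing
in their examples from the monotonicity of $G_\lambda$. The hypercontractivity ribbon~\cite{AG}
arises in this way from the Gray-Wyner problem.

This is an implication in one direction, and it does not explain the other known examples. The
function that~\cite{BG} attaches to its variance-based regions is the supremum of a quadratic
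form, so its only values are $0$ and $+\infty$. The tensorization of the
$\Phi$-ribbons~\cite{BGphi} and of the recent matrix $\Phi$-ribbons~\cite{WG} was proved by
separate arguments. We are not aware of an earlier converse.

The additive function that we use is a variant of Wyner's common information~\cite{Wyner,LXC},
and our single-letterization follows his. The closest earlier construction is the
information-correlation function of Yu, Li and Chen~\cite{YLC}. It is the special case of our
function that corresponds to maximal correlation.

\subsection{Two-way channels}
The last part of~\cite{BG} concerns two-way channels of zero capacity, or no-signaling boxes.
Its main example is the isotropic box $\PR_\eta$, which has inputs $x,y\in\{0,1\}$, outputs
$a,b\in\{\pm1\}$, and
$$\PR_\eta(a,b|x,y)=\tfrac14\big(1+\eta\,ab\,(-1)^{xy}\big),\qquad 0\leq\eta\leq1.$$
Lang, V\'ertesi and Navascu\'es~\cite[Conjecture~1]{LVN} state the conjecture that for
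$1/2<\eta<\eta'<1$, no number of copies of $\PR_\eta$, together with shared randomness, can
simulate $\PR_{\eta'}$. This was proved for two copies by Short~\cite{Short}, for up to nine by
Forster~\cite{Forster}, and for an unspecified infinite set of $\eta$ by Dukaric and
Wolf~\cite{DW}. Using maximal correlation, Beigi and Gohari~\cite{BGmon} proved it for all
$\eta\geq1/\sqrt2$, and also for every $\eta$ if shared randomness is forbidden. To our knowledge
the range $1/2<\eta<1/\sqrt2$ has remained open; see also the account
in~\cite[Sec.~4.3.3]{Bot}.\footnote{The full statement was announced in the 2011
preprints~\cite{Duk}, through a continuity argument for interpolated norms that we could not
confirm. The later papers~\cite{LVN,BGmon} treat it as open. We do not use those preprints.}

\subsection{Our contributions}
Our main result, Theorem~\ref{thm:main}, turns the implication of~\cite{BG} into an equivalence.
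A region is closed, tensorizes and satisfies data processing if and only if it has the
form~\eqref{eq:dual} for a lower semicontinuous family of finite, additive, monotone functions.
These functions can be taken to be optimal rates (Theorem~\ref{thm:capacity}). For scalar
measures they combine into a single additive rate region in the plane
(Theorem~\ref{thm:scalar}).

One would also like $G_\lambda$ to be convex in $\lambda$ whenever the region is convex, and one
would like the same theory for two-way channels. The first wish fails for three or more parties
(Theorem~\ref{thm:convex}); we do not settle it for two. The second fails already for maximal
correlation (Theorem~\ref{thm:boxfail}).

Thus tensorizing measures for channels need not come from additive ones. We construct a measure
directly (Theorem~\ref{thm:nu}) and use it to prove the conjecture on isotropic boxes in its whole
range (Theorem~\ref{thm:iso}). We also find the optimal bound when the parties share entanglement
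(Theorem~\ref{thm:ent}).

\subsection{Structure of the paper}
Section~\ref{sec:main} proves the converse and gives its operational meaning.
Section~\ref{sec:examples} contains examples, and Section~\ref{sec:convex} treats convex regions.
Section~\ref{sec:boxes}, on two-way channels, can be read independently. Shared entanglement is
deferred to the appendix.

\subsection{Notation}
All alphabets are finite. The number of parties $k\geq2$ is fixed, and a \emph{source} is a
distribution $p$ of $X=(X_1,\dots,X_k)$ on a set $\cX=\cX_1\times\dots\times\cX_k$. In
$p\times q$ the $i$-th party holds the $i$-th components of independent samples of $p$ and $q$.
We write $p\succeq q$ if $q$ is obtained from $p$ by independent local channels. The constant
source is denoted by $o$.

A \emph{monotone} is a real-valued function $G$ of sources such that $p\succeq q$ implies
$G(p)\geq G(q)$. It is \emph{additive} if $G(p\times q)=G(p)+G(q)$, and \emph{weakly additive} if
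$G(p^n)=nG(p)$. In either case $G(o)=0$, and hence $G\geq0$.

The maximal correlation $\rho(Y,Z)$ is the least $r\geq 0$ such that
$|\Cov(f,g)|\leq r\sqrt{\Var[f]\Var[g]}$ for all $f(Y)$ and $g(Z)$. Equivalently, it is the $L^2$
norm of $\E[\,\cdot\,|Y]$ on mean-zero functions of $Z$. It is a monotone, and
$\rho(p\times q)=\max\{\rho(p),\rho(q)\}$~\cite{Wits}.

\section{From tensorization to additivity}\label{sec:main}
Let $\Lambda$ be a metric space of parameters. A \emph{region} assigns a set
$\Upsilon(p)\subseteq\Lambda$ to each source, with the normalization $\Upsilon(o)=\Lambda$. It
satisfies \emph{data processing} if $p\succeq q$ implies $\Upsilon(p)\subseteq\Upsilon(q)$. It
\emph{tensorizes} if $\Upsilon(p\times q)=\Upsilon(p)\cap\Upsilon(q)$, and \emph{weakly
tensorizes} if $\Upsilon(p^n)=\Upsilon(p)$. It is \emph{closed} if, for each fixed $\cX$, the set
of pairs $(p,\lambda)$ with $\lambda\in\Upsilon(p)$ is closed.

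The idea is to regard the sources in
$$\cC_\lambda=\{p\,|\,\lambda\in\Upsilon(p)\}$$
as free, and to ask how much information must be revealed about a source to make it free. Define
\begin{align}\label{eq:J}
J_\lambda(p)=\inf\big\{I(W;X)\;\big|\; X\sim p,\ \ p_{X|W=w}\in\cC_\lambda \text{ for all } w\big\},
\end{align}
where $W$ ranges over finite random variables. When $\cC_\lambda$ consists of the sources with
independent components, this is Wyner's common information.

\begin{theorem}\label{thm:main}
For a region $\Upsilon$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\Upsilon$ is closed, satisfies data processing, and tensorizes.
\item[(b)] $\Upsilon(p)=\{\lambda\,|\,G_\lambda(p)\leq0\}$ for a family of additive monotones
$G_\lambda$ that is lower semicontinuous in $(p,\lambda)$ for each fixed $\cX$.
\end{enumerate}
In (b) one may take $G_\lambda=J_\lambda$. The equivalence also holds with weak tensorization in
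(a) and weak additivity in (b), and then one may take
$G_\lambda(p)=\lim_n\frac1nJ_\lambda(p^n)$. In both cases $0\leq G_\lambda(p)\leq H(X)$.
\end{theorem}

We first collect the properties of $J_\lambda$ that do not depend on tensorization.

\begin{lemma}\label{lem:J}
Suppose that $\Upsilon$ is closed and satisfies data processing. Then:
\begin{enumerate}
\item[(i)] $0\leq J_\lambda(p)\leq H(X)$, the infimum in~\eqref{eq:J} is attained, and
$J_\lambda(p)$ is lower semicontinuous in $(p,\lambda)$.
\item[(ii)] $J_\lambda(p)=0$ if and only if $\lambda\in\Upsilon(p)$.
\item[(iii)] $J_\lambda$ is a monotone, and $J_\lambda(p\times q)\geq J_\lambda(p)+J_\lambda(q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Point masses can be obtained from $o$, so they lie in $\cC_\lambda$ and $W=X$ is feasible.
In general a feasible $W$ is a decomposition $p=\sum_w\pi_wp_w$ with $p_w\in\cC_\lambda$, and its
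cost is $H(p)-\sum_w\pi_wH(p_w)$. By Carath\'eodory's theorem, applied to the points
$(p_w,H(p_w))$, it suffices to use $|\cX|+1$ terms.

Let $(p^{(j)},\lambda^{(j)})$ converge to $(p,\lambda)$. For each $j$ choose a decomposition with
$|\cX|+1$ terms whose cost is within $1/j$ of the infimum. Pass to a subsequence along which the
costs tend to their lower limit and all weights and components converge. Since $\Upsilon$ is
closed, the limit is feasible for $(p,\lambda)$. Since entropy is continuous, its cost is
$\liminf_jJ_{\lambda^{(j)}}(p^{(j)})$. This proves lower semicontinuity, and a constant sequence
gives attainment.

(ii) If $p\in\cC_\lambda$, take $W$ constant. If $J_\lambda(p)=0$, an optimal $W$ is independent
of $X$, so $p=p_{X|W=w}\in\cC_\lambda$.

(iii) Let $W$ be optimal for $X$, and apply local channels to $X$ to obtain $Y$. Each $p_{Y|W=w}$
is in $\cC_\lambda$ by data processing, and $I(W;Y)\leq I(W;X)$. So $J_\lambda$ is a monotone.
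Next let $W$ be optimal for $(X,X')\sim p\times q$. Discarding a component is a local operation,
so $W$ is feasible for each of $X$ and $X'$. Their independence gives
$$I(W;XX')=I(W;X)+I(WX;X')\geq I(W;X)+I(W;X')\geq J_\lambda(p)+J_\lambda(q).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication from (b) to (a) is the direction of~\cite{BG}. Lower semicontinuity gives
closedness, and monotonicity gives data processing. Since $G_\lambda\geq0$, additivity gives
tensorization, and weak additivity gives weak tensorization.

Assume (a). By Lemma~\ref{lem:J} it remains to prove that $J_\lambda$ is subadditive. Take
independent optimal pairs $(W,X)$ and $(W',X')$ for $p$ and $q$. Given $(W,W')$, the law of
$(X,X')$ is a product of two members of $\cC_\lambda$, and so it lies in $\cC_\lambda$ by
tensorization. Therefore
$$J_\lambda(p\times q)\leq I(WW';XX')=J_\lambda(p)+J_\lambda(q).$$

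Now assume only weak tensorization. By superadditivity and Fekete's lemma,
$$G_\lambda(p)=\lim_n\tfrac1nJ_\lambda(p^n)=\sup_n\tfrac1nJ_\lambda(p^n)\leq H(X).$$
The limit formula shows that $G_\lambda$ is a weakly additive monotone. The supremum formula shows
that it is lower semicontinuous, and that it vanishes exactly when
$\lambda\in\bigcap_n\Upsilon(p^n)=\Upsilon(p)$.
\end{proof}

\subsection{A source simulation problem}
The additive functions of~\cite{BG} come from coding problems, and so does $J_\lambda$. Suppose
that the parties can sample any source in $\cC_\lambda$ at no cost, and pay only for the common
randomness that tells them which source to sample. Call $R$ \emph{achievable} for $p$ if for each
$n$ there are $M\leq2^{nR}$ sources $q_1,\dots,q_M\in\cC_\lambda$ on $\cX^n$ such that
$$\epsilon_n=\Big\|\frac1M\sum_{m=1}^Mq_m-p^n\Big\|_1$$
tends to zero.

\begin{theorem}\label{thm:capacity}
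Under condition (a) of Theorem~\ref{thm:main}, the infimum of the achievable rates is
$J_\lambda(p)$.
\end{theorem}

\begin{proof}
We use the soft covering lemma~\cite{Wyner}, in the form of~\cite[Lemma~IV.1]{Cuff}: if
$R>I(W;X)$, there are $M\leq 2^{nR}$ words $w^n(m)$ such that the average over $m$ of
$\prod_{i}p_{X|W=w_i(m)}$ is at vanishing total variation distance from $p^n$. Take $W$ optimal
in~\eqref{eq:J}. Each of these products lies in $\cC_\lambda$ by tensorization, so every
$R>J_\lambda(p)$ is achievable.

Conversely, let $W$ be uniform on $\{1,\dots,M\}$, and let $X^n=(X^{(1)},\dots,X^{(n)})$ have law
$q_W$. The law $p^{(i)}$ of $X^{(i)}$ is within $\epsilon_n$ of $p$. Continuity of entropy gives
$H(X^{(i)})=H(p)+o(1)$, uniformly in $i$, and $H(X^n)=nH(p)+o(n)$. By data processing, $W$ is
feasible for each $X^{(i)}$. Thus
$$nR\geq H(X^n)-\sum_iH(X^{(i)}|W)=\sum_iI(W;X^{(i)})-o(n)\geq\sum_iJ_\lambda(p^{(i)})-o(n).$$
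Lower semicontinuity now gives $R\geq J_\lambda(p)$.
\end{proof}

\subsection{Connection with initial efficiency}
For a convex rate region in $\mathbb R_+^2$ in which $R_2=0$ forces $R_1=0$, the initial
efficiency of $R_1$ with respect to $R_2$ is the supremum of $R_1/R_2$ over the region. We take
it to be zero if the region is $\{0\}$. Initial efficiencies of additive regions
tensorize~\cite[Sec.~2.2]{BG}. The converse holds here too.

\begin{theorem}\label{thm:scalar}
Let $\mu$ be a lower semicontinuous monotone with values in $[0,1]$, such that $\mu(o)=0$ and
$\mu(p\times q)=\max\{\mu(p),\mu(q)\}$. Then $\mu(p)$ is the initial efficiency of a bounded
convex region $\cR(p)\subseteq\mathbb R_+^2$ that satisfies
$$\cR(p\times q)=\cR(p)+\cR(q),\qquad\text{and}\qquad \cR(q)\subseteq\cR(p)\ \text{ if } p\succeq q.$$
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main} to $\Upsilon(p)=[\mu(p),1]$, with $\Lambda=[0,1]$. The function
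$t\mapsto J_t(p)$ is bounded and non-increasing, and it is positive exactly when $t<\mu(p)$. Let
$$\cR(p)=\Big\{\Big(\int_0^1t\varphi(t)\,dt,\ \int_0^1\varphi(t)\,dt\Big)\ \Big|\
\varphi\text{ measurable},\ 0\leq\varphi(t)\leq J_t(p)\Big\}.$$
This set is bounded and convex, and it is monotone because each $J_t$ is. A function between $0$
and $J_t(p)+J_t(q)$ splits as $\min\{\varphi,J_t(p)\}$ plus a function between $0$ and $J_t(q)$,
which gives additivity. Finally, for $\lambda\in[0,1]$,
$$\max_{R\in\cR(p)}(R_1-\lambda R_2)=\int_\lambda^1(t-\lambda)J_t(p)\,dt,$$
and this is non-positive if and only if $\lambda\geq\mu(p)$.
\end{proof}

\section{Examples}\label{sec:examples}
\subsection{Maximal correlation and the ribbons}
The $\Phi$-ribbon~\cite{BGphi} is the set of $\lambda\in[0,1]^k$ such that
$$\sum_i\lambda_iH_\Phi(\E[f|X_i])\leq H_\Phi(f)\qquad\text{for all } f(X),$$
where $H_\Phi(f)=\E[\Phi(f)]-\Phi(\E[f])$. For fixed $f$ both sides are continuous in
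$(p,\lambda)$, so the region is closed. The same reasoning applies to the matrix
$\Phi$-ribbons~\cite{WG} and to the variance-based regions of~\cite{BG}. These regions are known
to tensorize and to satisfy data processing, so each is the zero set of a finite additive
monotone. Likewise $\rho$ is lower semicontinuous, and by Theorem~\ref{thm:scalar} it is an
initial efficiency.

\subsection{Non-interactive distribution simulation}
Fix a source $d$. Let $\langle d\rangle$ be the class of sources that can be approximated
arbitrarily well by sources $q$ with $d^N\succeq q$, where $N$ is unrestricted. This class is
closed under limits, products and local channels. It therefore defines a region satisfying (a),
with $\Lambda$ a single point. Write $J_d$ for the associated function~\eqref{eq:J}.

\begin{corollary}
The least rate of common randomness needed to simulate $p^n$ from an unlimited supply of $d$ is
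$J_d(p)$. Moreover, the following are equivalent:
\begin{enumerate}
\item[(i)] $p\in\langle d\rangle$;
\item[(ii)] $J_d(p)=0$;
\item[(iii)] every lower semicontinuous additive monotone that vanishes on $d$ vanishes on $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Given the common randomness, the parties can produce a dense subset of $\langle d\rangle$ and
nothing outside it. So the first claim is Theorem~\ref{thm:capacity}. A function as in (iii)
vanishes on $d^N$, on its local images, and on their limits; hence (i) implies (iii). Since $J_d$
is such a function, (iii) implies (ii). By Lemma~\ref{lem:J}, (ii) implies (i).
\end{proof}

In particular, if one copy of $p$ cannot be simulated from $d$, then $n$ copies require a number
of common random bits linear in $n$, however many samples of $d$ are used.

\section{Convex regions}\label{sec:convex}
A function obtained by maximizing an affine function of $\lambda$ over a rate region is convex in
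$\lambda$. Suppose then that $\Lambda$ and all the sets $\Upsilon(p)$ are non-empty closed convex
subsets of a Euclidean space. Can $G_\lambda$ be chosen convex?

If weak additivity is enough, there is an easy formal solution: multiply the distance from
$\lambda$ to $\Upsilon(p)$ by the additive monotone $\sum_iH(X_i)-H(X)$. With full additivity the
answer is negative. The proof hides many correlated bits behind a single bit, in the spirit of
the locking of correlations~\cite{Lock}.

\begin{theorem}\label{thm:convex}
Let $k\geq3$. There is a region that satisfies condition (a) of Theorem~\ref{thm:main}, whose
values are non-empty compact convex subsets of the plane, and which is not of the
form~\eqref{eq:dual} for any family of additive monotones that is convex in $\lambda$.
\end{theorem}

\begin{proof}
We ignore all parties but the first three. Consider the classes
$$\mathcal D_{-1}=\{X_3\text{ independent of }X_1X_2\},\quad
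\mathcal D_0=\{\rho(X_1X_3,X_2)\leq\tfrac14\},\quad
\mathcal D_1=\{\rho(X_1,X_2)\leq\tfrac14\}.$$
Each is closed under limits, products and local channels. Also
$\mathcal D_{-1}\cap\mathcal D_1\subseteq\mathcal D_0$, because an independent $X_3$ acts as
private randomness. Let $\Upsilon(p)$ be the convex hull of the origin and of those points
$(j,1)$ for which $p\in\mathcal D_j$, and let $\Lambda=\Upsilon(o)$. This region is closed and
satisfies data processing. For $0<t\leq1$, the class of sources whose region contains $(ts,t)$ is
$\mathcal D_s$ if $s\in\{-1,0,1\}$. It is $\mathcal D_0\cap\mathcal D_1$ if $0<s<1$, and
$\mathcal D_0\cap\mathcal D_{-1}$ if $-1<s<0$. Hence $\Upsilon$ tensorizes.

Suppose that a convex family exists, and write $G_j$ for $G_{(j,1)}$. Then $G_j$ vanishes exactly
on $\mathcal D_j$, and $G_0\leq\frac12(G_{-1}+G_1)$. Let $A$ be uniform on $\{\pm1\}^n$, let
$\theta$ be a uniform sign, and let $\xi$ consist of $n$ i.i.d.\ signs of mean $1/2$, all three
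independent. With products of strings taken coordinatewise, let $z_n$ be the law of
$$(X_1,X_2,X_3)=(A,\ \theta A\xi,\ \theta).$$
We estimate the three functions at $z_n$.

First, for $I\subseteq\{1,\dots,n\}$ write $\chi_I(a)=\prod_{i\in I}a_i$. Then
$\E[\chi_I(X_2)|X_1]$ equals $2^{-|I|}\chi_I(X_1)$ for even $|I|$, and it is zero for odd $|I|$.
Thus $\rho(X_1,X_2)\leq1/4$, and $G_1(z_n)=0$.

Second, $z_n$ is obtained locally from the source $(A,A\xi,\text{constant})\in\mathcal D_{-1}$
together with the source $e$ in which parties $2$ and $3$ share a uniform sign. Thus
$G_{-1}(z_n)\leq G_{-1}(e)$.

Third, let $d\in\mathcal D_0$ be the source in which parties $1$ and $3$ share a uniform sign and
party $2$ has a constant. With a string $Z$ from $d^n$, the parties can turn $z_n$ into
$(AZ,\ \theta A\xi,\ \theta Z)$. This has law $p^n$, where under $p$ the variables $X_1,X_3$ are
independent uniform signs and $X_2=X_1X_3\xi_1$. Thus $G_0(z_n)\geq nG_0(p)$.

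Together these give $nG_0(p)\leq\frac12G_{-1}(e)$ for every $n$, so $G_0(p)=0$. But
$\rho(X_1X_3,X_2)=1/2$ under $p$, so $p\notin\mathcal D_0$. This is a contradiction.
\end{proof}

\section{Two-way channels}\label{sec:boxes}
A \emph{box} is a channel $p(a,b|x,y)$ for which the marginal of $a$ does not depend on $y$, and
the marginal of $b$ does not depend on $x$. A bipartite source is a box with trivial inputs.

In a \emph{deterministic wiring} of boxes $p_1,\dots,p_n$, Alice receives an input $x$ and then
uses each box once. Which box she uses next, and with which input, may depend on $x$ and on the
outputs she has seen. Her final output is a function of $x$ and of these outputs. Bob does the
same with his input $y$, in an order of his own. Let $u_i(x,\mathbf a)$ and $v_i(y,\mathbf b)$
be the inputs given to box $i$ when the vectors of outputs are $\mathbf a$ and $\mathbf b$. These
vectors have joint law
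\begin{align}\label{eq:wiring}
\prod_{i=1}^np_i\big(a_i,b_i\,\big|\,u_i(x,\mathbf a),v_i(y,\mathbf b)\big).
\end{align}
A \emph{wiring} is a convex combination of deterministic wirings, so it includes both private and
shared randomness. We write $p\times q$ for the parallel use of two boxes.

\subsection{Failure of the converse}
Let $\rho(p)=\max_{x,y}\rho(A,B|X=x,Y=y)$ be the maximal correlation of a box. It does not
increase under deterministic wirings~\cite{BGmon}. Nevertheless, it has no additive counterpart.

\begin{theorem}\label{thm:boxfail}
Let $0<r<1$. No real-valued function $G$ of boxes has all three of the following properties:
$G(p^n)=nG(p)$; $G(q)\leq\sum_iG(p_i)$ whenever $q$ is a deterministic wiring of
$p_1,\dots,p_n$; and $G(p)\leq0$ exactly when $\rho(p)\leq r$.
\end{theorem}

\begin{proof}
Put $\eta=\sqrt r$ and fix $m$ with $2^{-m/2}\leq\eta$. Let $U,V$ be uniform on $\{0,1\}^m$, let
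$A$ be uniform on $\{\pm1\}^n$, and let $\xi$ consist of $n$ i.i.d.\ signs of mean $\eta$, all
independent. Let $\ell_n$ be the source that gives $(U,A)$ to Alice and $(V,B)$ to Bob, where
$B=(-1)^{U\cdot V}A\xi$. Both marginals are uniform, and with $\chi_I(a)=\prod_{i\in I}a_i$,
$$\E\big[g(V)\chi_I(B)\,\big|\,U,A\big]=\eta^{|I|}\chi_I(A)\,\E_V\big[g(V)(-1)^{|I|\,U\cdot V}\big].$$
Different sets $I$ give orthogonal functions on both sides. For $I=\emptyset$ and $\E[g]=0$ the
right side vanishes. For even $|I|>0$ its norm is at most $\eta^2\|g\|_2$. For odd $|I|$ its norm
is at most $\eta2^{-m/2}\|g\|_2$, by Parseval's identity. Hence $\rho(\ell_n)\leq r$ and
$G(\ell_n)\leq0$.

The parties now feed $(U_j,V_j)$ into $m$ copies of $\PR_1$, and each multiplies the string $A$ or
$B$ by the product of his or her $m$ outputs. This cancels the sign $(-1)^{U\cdot V}$ and leaves
$s^n$, where $s$ is a pair of uniform signs with correlation $\eta$. So $nG(s)\leq mG(\PR_1)$ for
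all $n$. It follows that $G(s)\leq0$, although $\rho(s)=\eta>r$.
\end{proof}

\subsection{A measure that tolerates shared randomness}
Maximal correlation has a second drawback for boxes: one shared bit raises it to $1$. We
therefore measure a different correlation, namely that between \emph{two copies of Bob}, each of
whom is correlated with Alice as the box prescribes. Extensions by a second copy of a party
appear in the study of monogamy~\cite{MAG} and in the ``Ghost World'' of~\cite{LVN}. Those
extensions are no-signaling. Ours may depend on Alice's input, and so they exist for every box.

A \emph{table} $s=(s_y)_y$ lists one output of Bob for each of his inputs. Let $\cV$ be the space
of functions of tables of the form $g(s)=\sum_yg_y(s_y)$.

\begin{definition}
A \emph{doubling} of $p$ at the input $x$ is a random triple $(A,S,S')$, with $S$ and $S'$ tables,
such that for every $y$ both $(A,S_y)$ and $(A,S'_y)$ have law $p(\cdot,\cdot|x,y)$. It has
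\emph{strength at most $r$} if
$$|\Cov(g(S),h(S'))|\leq r\sqrt{\Var[g(S)]\,\Var[h(S')]}\qquad\text{for all } g,h\in\cV.$$
Let $\kappa(p)$ be the infimum of $r\geq0$ such that $p$ has a doubling of strength at most $r$ at
every $x$. Let
$$\nu(p)=\inf\Big\{\max_j\kappa(p_j)\ \Big|\ p\text{ is a convex combination of finitely many boxes } p_j\Big\}.$$
\end{definition}

One doubling is obtained by drawing all entries of both tables independently given $A$. Thus
$0\leq\nu\leq\kappa\leq1$. Deterministic boxes have $\kappa=0$, so their mixtures, the local
boxes, have $\nu=0$.

\begin{theorem}\label{thm:nu}
If $q$ is a wiring of $p_1,\dots,p_n$, then $\nu(q)\leq\max_i\nu(p_i)$. In particular,
$\nu(p\times p')=\max\{\nu(p),\nu(p')\}$.
\end{theorem}

The main step is the following lemma. Its proof is a martingale form of the usual tensorization
argument for $\rho$. It follows Alice's order only; Bob's order disappears once his boxes are
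replaced by tables.

\begin{lemma}\label{lem:kappa}
If $q$ is a deterministic wiring of $p_1,\dots,p_n$, then $\kappa(q)\leq\max_i\kappa(p_i)$.
\end{lemma}

\begin{proof}
Let $r>\max_i\kappa(p_i)$. For each box and each input of Alice, choose a doubling of strength at
most $r$. Fix $x$ and run Alice's strategy. When she uses box $i$ with input $u$, draw a fresh
sample $(A_i,S_i,S_i')$ of the chosen doubling and give her $A_i$. Let $F$ be her final output.
Let $T_y$ be Bob's final output on input $y$ when each box $i$ answers his input $v$ by
$S_{i,v}$. Define $T'_y$ in the same way from the tables $S'_i$. We claim that $(F,T,T')$ is a
doubling of $q$ at $x$ of strength at most $r$.

The indicator that Bob sees the output vector $\mathbf b$ on input $y$ is
\begin{align}\label{eq:ind}
\prod_{i=1}^n\mathbf 1\{S_{i,v_i(y,\mathbf b)}=b_i\}.
\end{align}
The probability that Alice sees $\mathbf a$ and that the tables are $s_1,\dots,s_n$ is the product
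over $i$ of the probability of $(a_i,s_i)$ in the doubling at $u_i(x,\mathbf a)$. Summing this
against~\eqref{eq:ind} gives~\eqref{eq:wiring}. So $(F,T_y)$ has the required law, and by the same
argument so does $(F,T_y')$.

Let $\cV_i$ be the space $\cV$ for box $i$. By~\eqref{eq:ind}, every function $\sum_yg_y(T_y)$ is
an element of $\mathcal W=\cV_1\otimes\dots\otimes\cV_n$ evaluated at $(S_1,\dots,S_n)$. It
therefore suffices to bound the correlation of $g(S_1,\dots,S_n)$ and $h(S'_1,\dots,S'_n)$ for
$g,h\in\mathcal W$.

For $\phi\in\cV_i$, the expectations of $\phi(S_i)$ and $\phi(S_i')$ in a doubling involve only
Bob's marginals $p_i(b|v)$. By no-signaling they have a common value $m_i(\phi)$ that does not
depend on Alice's input. Let $\cF_t$ be generated by the first $t$ triples drawn, and let $I_t$
be the set of the first $t$ boxes used. For $g=g_1\otimes\dots\otimes g_n$ put
\begin{align}\label{eq:mart}
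M_t=\prod_{i\in I_t}g_i(S_i)\prod_{i\notin I_t}m_i(g_i),
\end{align}
and extend this definition linearly to $\mathcal W$. Define $N_t$ in the same way from $h$ and
the tables $S'_i$. Then $M_0,N_0$ are constants, and $M_n,N_n$ are the two variables of interest.

Given $\cF_{t-1}$, the next box $i$ and its input are determined. Moreover $M_t=\phi(S_i)$ and
$N_t=\psi(S'_i)$ for some $\cF_{t-1}$-measurable $\phi,\psi\in\cV_i$ with $m_i(\phi)=M_{t-1}$ and
$m_i(\psi)=N_{t-1}$. Hence $M$ and $N$ are martingales, and their increments satisfy
$$\big|\E[\Delta M_t\,\Delta N_t|\cF_{t-1}]\big|\leq
r\sqrt{\E[(\Delta M_t)^2|\cF_{t-1}]\;\E[(\Delta N_t)^2|\cF_{t-1}]}.$$
Take expectations, sum over $t$, and apply the Cauchy-Schwarz inequality. Since increments at
different times are orthogonal, we obtain $|\Cov(M_n,N_n)|\leq r\sqrt{\Var[M_n]\Var[N_n]}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nu}]
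Let $r>\max_i\nu(p_i)$, and write each $p_i$ as a mixture of boxes with $\kappa<r$. The
expression~\eqref{eq:wiring} is affine in each $p_i$. So $q$ is a mixture of deterministic wirings
of boxes with $\kappa<r$, and Lemma~\ref{lem:kappa} gives $\nu(q)\leq r$. For the last claim, note
that $p\times p'$ is a wiring of $p$ and $p'$, and that each factor is a wiring of $p\times p'$.
\end{proof}

\subsection{Isotropic boxes}
For a box with inputs in $\{0,1\}$ and outputs in $\{\pm1\}$, let $c_{xy}=\E[AB|x,y]$ and
$$\CHSH(p)=c_{00}+c_{01}+c_{10}-c_{11}.$$
Thus $\CHSH(\PR_\eta)=4\eta$.

\begin{lemma}\label{lem:chsh}
Every such box satisfies $\CHSH(p)\leq2+2\nu(p)$.
\end{lemma}

\begin{proof}
Since $\CHSH$ is affine, it suffices to prove the bound with $\kappa$ in place of $\nu$. Let
$r>\kappa(p)$, and let $\bar b_y$ be the mean of Bob's output on input $y$, which does not depend
on $x$. Take a doubling at $x$ of strength at most $r$. Using $|s+s'|=1+ss'$ for signs $s,s'$, we
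find
\begin{align*}
c_{x0}+(-1)^xc_{x1}&=\E\big[A\,(S_0+(-1)^xS'_1)\big]\\
&\leq1+(-1)^x\,\E[S_0S'_1]\\
&\leq1+(-1)^x\,\bar b_0\bar b_1+r.
\end{align*}
The middle term cancels when we add the inequalities for $x=0$ and $x=1$.
\end{proof}

\begin{theorem}\label{thm:iso}
We have $\nu(\PR_\eta)=\max\{0,2\eta-1\}$. Consequently, every wiring $q$ of any number of copies
of $\PR_\eta$ satisfies
$$\CHSH(q)\leq\max\{2,4\eta\}.$$
In particular, for $1/2\leq\eta<\eta'\leq1$, the box $\PR_{\eta'}$ is not a limit of wirings of
$\PR_\eta$, even with unlimited shared randomness.
\end{theorem}

\begin{proof}
For $\eta\leq1/2$ the box is local, so $\nu=0$. Let $\eta\geq1/2$ and fix $x$. Let $A$ be a
uniform sign. Independently of $A$, let $(\xi,\xi')$ equal $(1,1)$ with probability $\eta$, and
each of $(1,-1)$ and $(-1,1)$ with probability $(1-\eta)/2$. Then $\E[\xi]=\E[\xi']=\eta$ and
$\E[\xi\xi']=2\eta-1$. The tables
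$$S_y=(-1)^{xy}A\xi,\qquad S'_y=(-1)^{xy}A\xi'$$
form a doubling of $\PR_\eta$ at $x$. Any function of $S$ is an affine function of the uniform
sign $A\xi$, and any function of $S'$ is an affine function of the uniform sign $A\xi'$. These two
signs have correlation $2\eta-1$, so $\nu\leq\kappa\leq2\eta-1$. Lemma~\ref{lem:chsh} gives the
reverse inequality. The bound on wirings follows from Theorem~\ref{thm:nu} and
Lemma~\ref{lem:chsh}, and it passes to limits.
\end{proof}

The bound is attained, either by constant outputs or by a single copy of the box. It also follows
that for each $r\in[0,1]$ the set $\{p\,|\,\nu(p)\leq r\}$ is convex and closed under wirings, and
that its largest $\CHSH$ value is exactly $2+2r$.

\section{Conclusion and Future Work}
For sources, closed tensorizing measures of correlation are precisely the zero sets of lower
semicontinuous additive monotones, and these monotones can be taken to be simulation rates. For
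two-way channels there are tensorizing measures that do not arise in this way. A direct
construction of a tensorizing measure settles the distillation problem for isotropic boxes.

Several questions remain. We do not know whether the example of Theorem~\ref{thm:convex} has an
analogue for two parties. Formula~\eqref{eq:J} is single-letter, but evaluating it requires a
description of $\cC_\lambda$, which for $\langle d\rangle$ is the simulation problem itself.
Finally, we have computed $\nu$ only for local and isotropic boxes, and its values elsewhere would
give further bounds on distillation.

\appendix
\section{Isotropic boxes with shared entanglement}
Suppose that the parties also share a finite-dimensional quantum state $\omega$. For each external
input, each party follows a finite decision tree. At each node the party either applies a quantum
instrument to his or her own system or uses a new box, and every box is used once on each branch.
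By refining the outcomes we may assume that each outcome has a single Kraus operator. A leaf
$\alpha$ of Alice's tree then carries a Kraus operator $K_\alpha$, the inputs $u_i$ and outputs
$a_i$ of the boxes, and a final output. Similarly, a leaf $\beta$ of Bob's tree carries $L_\beta$,
$v_i$, $b_i$ and a final output $b(\beta)$. The probability of a pair of leaves is
\begin{align}\label{eq:qwiring}
\Tr\big[\omega\,(K_\alpha^\dagger K_\alpha\otimes L_\beta^\dagger L_\beta)\big]
\prod_i\PR_\eta(a_i,b_i|u_i,v_i).
\end{align}

\begin{theorem}\label{thm:ent}
Every box $q$ obtained in this way satisfies $\CHSH(q)\leq\max\{2\sqrt2,4\eta\}$.
\end{theorem}

Again the bound is attained, by entanglement alone or by a single box.

\begin{proof}
For tables $s=(s_1,\dots,s_n)$, let
$$B_y(s)=\sum_\beta b(\beta)\,L_\beta^\dagger L_\beta\prod_i\mathbf 1\{s_{i,v_i(\beta)}=b_i(\beta)\},$$
where the sum is over the leaves of Bob's tree for input $y$. With the tables fixed, that tree is
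an ordinary measurement. Hence $B_y(s)$ is Hermitian with norm at most $1$. Its matrix entries lie
in the complexification of the space $\mathcal W$ of Lemma~\ref{lem:kappa}.

Fix $x$ and run Alice's tree, padded so that every branch has $N$ steps. When she uses box $i$
with input $u$, give her a uniform sign $A_i$. Also draw an independent sign $\xi_i$ of mean
$\eta$, and set $S_{i,v}=(-1)^{uv}A_i\xi_i$. Let $\mathcal A_t$ be her record after $t$ steps, and
let $\cF_t$ contain in addition the signs $\xi_i$ drawn so far. Bob's conditional state $\sigma_t$
given $\mathcal A_t$ is an $\cF_t$-martingale that does not change at box steps. If $F$ is Alice's
final output, then~\eqref{eq:qwiring} gives $c_{xy}=\E\big[F\,\Tr(\sigma_NB_y(S))\big]$.

For a real linear combination $g$ of $B_0$ and $B_1$, define $M_t=M_t(g)$ entrywise
by~\eqref{eq:mart}, with $I_t$ the set of boxes used in the first $t$ steps. It does not change at
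measurement steps. At a box step it changes by $A_i\xi_iD_t$, where $D_t$ is Hermitian,
$\cF_{t-1}$-measurable and linear in $g$. Put $D_t=0$ at measurement steps. Since $A_i\xi_i$ is a
uniform sign given $\cF_{t-1}$,
\begin{align}\label{eq:V}
\E\,\Tr\big(\sigma_N\,g(S)^2\big)=\Tr(\sigma_0M_0^2)+V_x(g),\qquad
V_x(g)=\sum_t\E\,\Tr(\sigma_{t-1}D_t^2).
\end{align}
The signs $\xi_i$ do not affect Alice's record, so $\bar M_t=\E[M_t|\mathcal A_t]$ is obtained
from $M_t$ by replacing each $\xi_i$ with $\eta$. It changes only at box steps, where it changes
by $\eta A_i\,\E[D_t|\mathcal A_{t-1}]$. The same computation, together with the convexity of
$D\mapsto\Tr(\sigma D^2)$, gives
\begin{align}\label{eq:Vbar}
\E\,\Tr\big(\sigma_N\bar M_N^2\big)\leq\Tr(\sigma_0M_0^2)+\eta^2V_x(g).
\end{align}

Let $w_y=\Tr(\sigma_0M_0(B_y)^2)$, which does not depend on $x$, and let $w=w_0+w_1$.
By~\eqref{eq:V} we have $0\leq V_x(B_y)\leq1-w_y$, so $w\in[0,2]$. Put $g_x=B_0+(-1)^xB_1$. Since
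$V_x$ is a non-negative quadratic form, $V_x(g_x)\leq2(2-w)$. The quantity
$\gamma_x=c_{x0}+(-1)^xc_{x1}$ equals $\E[F\,\Tr(\sigma_N\bar M_N(g_x))]$. By the Cauchy-Schwarz
inequality, $\gamma_x^2$ is at most the left side of~\eqref{eq:Vbar} for $g=g_x$. Summing over $x$
and using the parallelogram identity for $M_0(g_0)$ and $M_0(g_1)$, we get
$$\gamma_0^2+\gamma_1^2\leq2w+4\eta^2(2-w)\leq\max\{4,8\eta^2\}.$$
Finally, $\CHSH(q)=\gamma_0+\gamma_1\leq\sqrt{2(\gamma_0^2+\gamma_1^2)}$.
\end{proof}

\end{document}
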